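\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Entire Weingarten graphs]{Entire graphs with monotonically related
principal curvatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
An entire graph in $\RR^3$ is a plane if its smaller principal curvature is a
$C^2$ function of the larger one, with negative derivative. The relation is not
required to be concave or uniformly elliptic, and it may degenerate at umbilic
points. This solves the Bernstein problem for elliptic Weingarten surfaces.
We also estimate the curvature of graphs over large discs.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

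Bernstein's theorem \cite{Be}, that entire minimal graphs in $\RR^3$ are planes,
has been extended in several directions. Heinz \cite{He} and Finn and Osserman
\cite{FO} strengthened it to a curvature estimate, Jenkins \cite{Je} treated
critical points of parametric functionals, and Simon \cite{Si} showed that it
suffices for the Gauss map to be quasiconformal. Another classical
generalization of minimal surfaces is the class of elliptic Weingarten surfaces
\cite{Ch,Ho,RS,ST}. Their principal curvatures satisfy
\begin{equation}\label{eq:W}
W(\kappa_1,\kappa_2)=0,\qquad\text{where}\quad
\frac{\partial W}{\partial\kappa_1}\frac{\partial W}{\partial\kappa_2}>0
\quad\text{on }\{W=0\},
\end{equation}
for a symmetric function $W\in C^2(\RR^2)$. The Bernstein problem for this class
asks whether planes are the only entire graphs in it (see \cite{FGM}). Simon's
theorem covers uniformly elliptic relations. Fern\'andez, G\'alvez and Mira
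\cite{FGM} gave a positive answer, valid also for complete multigraphs, when the
second fundamental form is bounded, and for a large family of non-uniformly
elliptic relations, along which one principal curvature stays bounded.

These results leave out relations such as
$e^{-\kappa_1}+e^{-\kappa_2}=2+\kappa_1+\kappa_2$, along which both principal
curvatures and their ratio are unbounded. To our knowledge the problem has
remained open for such relations. We show that monotonicity alone is enough,
and that ellipticity is not even needed at umbilic points:

\begin{theorem}\label{thm:main}
Let $f$ be continuous on $[\kappa_0,\kappa_\infty)$, where
$\kappa_0<\kappa_\infty\leq\infty$, with $f(\kappa_0)=\kappa_0$. Suppose that
$f$ is $C^2$ with $f'<0$ on $(\kappa_0,\kappa_\infty)$. If $u\in C^2(\RR^2)$ and
the principal curvatures $\kappa_1\geq\kappa_2$ of the graph of $u$ satisfy
\begin{equation}\label{eq:rel}
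\kappa_2=f(\kappa_1)
\end{equation}
at every point, then $u$ is affine. In particular, every entire graph satisfying
an equation \eqref{eq:W} is a plane.
\end{theorem}

The proof compares the graph with a bounded solution of \eqref{eq:rel} whose
Gauss map is a diffeomorphism onto the open upper hemisphere. An index count
shows that the two surfaces cannot have contact of second order. This part is
modelled on the use of Scherk's surface in \cite{FO}, and on the use of families
of solutions with prescribed $2$-jets by G\'alvez and Mira \cite{GM}. The
difficulty is to construct the comparison surfaces, since the relation has no
scale invariance and there are no uniform bounds on $f'$ or $f''$.

For this we use the idea by which Andrews \cite{An} removed concavity from the
theory of curvature flows of surfaces. The Codazzi identity leaves only four
components of the derivative of the curvature. At a critical point of a well
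chosen curvature quantity these are so constrained that the second derivatives
of the nonlinearity cancel. In \cite{An} the quantity is the pinching ratio,
which is adapted to the homogeneity of the speed. Here we use a quantity adapted
to invariance under rotations. The same kind of cancellation then gives a
maximum principle which holds for every monotone relation.

The final section gives the rate at which the curvature of a graph decays with
the size of its domain when the relation is nondegenerate at the umbilic, and
discusses the hypotheses.

\section{Notation and preliminary results}\label{sec:prelim}

The graph of $u$ is given the upward normal $\nu(Du)$, where
$\nu(p)=(-p,1)/\sqrt{1+|p|^2}$. Its principal curvatures are the eigenvalues of
the differential of the normal, or equivalently of the form
$-D^2u/\sqrt{1+|Du|^2}$ relative to the induced metric. We write $D_\rho(x)$ for
an open disc in $\RR^2$, $S_+$ for the open upper unit hemisphere, and $g$,
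$\nabla$ for the metric and connection of $S^2$.

For $W$ as in \eqref{eq:W}, each component of $\{W=0\}$ is a properly embedded
$C^2$ curve of negative slope, so it crosses the diagonal exactly once. On a
connected surface the pair $(\kappa_1,\kappa_2)$ stays in one component. Thus
\eqref{eq:W} is a special case of \eqref{eq:rel}.

Suppose $u$ is $C^2$ on the closure of $D_\rho(0)$. The function
$\sqrt{\rho^2-|x|^2}$ has infinite slope on the boundary, so
$u-\sqrt{\rho^2-|x|^2}$ has an interior minimum and $u+\sqrt{\rho^2-|x|^2}$ has an
interior maximum. Hence
\begin{equation}\label{eq:sphere}
\inf_{D_\rho(0)}\kappa_1\leq\frac1\rho,\qquad
\sup_{D_\rho(0)}\kappa_2\geq-\frac1\rho .
\end{equation}
Since \eqref{eq:rel} implies $\kappa_1\geq\kappa_0\geq\kappa_2$, there are no
entire solutions unless $\kappa_0=0$. We assume from now on that $\kappa_0=0$.

Three standard facts about elliptic equations in two variables will be used.
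\begin{enumerate}
\item[(A)] A $C^2$ solution of an equation $F(x,u,Du,D^2u)=0$, with $F$ of class
$C^2$ and elliptic along $u$, lies in $W^{4,q}_{\rm loc}$ for all $q<\infty$, and
so is $C^3$ \cite[Lemma 17.16]{GT}.
\item[(B)] Let $a^{ij}$ be continuous and positive definite. A function
$w\in C^1\cap W^{2,2}_{\rm loc}$ satisfying $a^{ij}w_{ij}\leq C|Dw|$ almost
everywhere is constant near any interior local minimum \cite[Theorem 9.6]{GT}.
\item[(C)] Let $w\in C^2$ solve an elliptic equation $a^{ij}w_{ij}+b^iw_i=0$ with
$C^1$ coefficients, and let $Dw(0)=0$. Then either $w$ is constant near $0$, or
$Dw=DP+o(|x|^{m-1})$, where $P\neq0$ is a homogeneous polynomial of degree
$m\geq2$ with $a^{ij}(0)P_{ij}=0$ \cite{HW}. In the second case $0$ is an
isolated zero of $Dw$, of index $1-m$.
\end{enumerate}

Let $u$ and $v$ be two solutions of \eqref{eq:rel} with $Du(x)=Dv(x)$, and put
$w=v-u$. If $D^2w(x)$ is semidefinite, then at $x$ each ordered principal
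curvature of one graph is at least the corresponding curvature of the other.
Since $f$ is strictly decreasing they are equal, and taking the trace gives
$D^2w(x)=0$. So either $\det D^2w(x)<0$ or $D^2w(x)=0$.

In the latter case, suppose that the point is not umbilic. Then
$\kappa_2-f(\kappa_1)$ is a $C^2$ function of $(Du,D^2u)$ near the common value
of these variables, and its derivative with respect to $D^2u$ is definite. By
(A), both $u$ and $v$ are $C^3$ near $x$. Subtracting their equations gives an
equation for $w$ to which (C) applies, with $m\geq3$. We have shown:

\begin{proposition}\label{prop:contact}
Let $u,v$ be $C^2$ solutions of \eqref{eq:rel} near $x$ with $Du(x)=Dv(x)$, and
suppose the graph of $v$ is not umbilic at $x$. Then either $Dv-Du$ vanishes
near $x$, or $x$ is an isolated zero of $Dv-Du$ of negative index. In the second
case the index is at most $-2$ if $D^2u(x)=D^2v(x)$.
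\end{proposition}

The comparison surfaces will be parametrized by their normals, so we rewrite the
relation in terms of radii of curvature. Call $f$ \emph{normalized} if
$\kappa_\infty=\infty$ and $f(\kappa)=-\kappa$ for large $\kappa$. Any $f$ agrees
with a normalized function on any given compact subinterval of its domain.

For normalized $f$ and $\kappa>0$, put $r_1=1/\kappa$, $r_2=1/f(\kappa)$ and
$\tau=\log(r_1-r_2)$. Then $r_1>0>r_2$, so $|r_i|<e^\tau$. The map
$\kappa\mapsto\tau$ is a decreasing $C^2$ diffeomorphism from $(0,\infty)$ to
$\RR$. As functions of $\tau$, the radii satisfy
\begin{equation}\label{eq:profile}
r_1-r_2=e^\tau,\qquad r_1'=ae^\tau,\qquad r_2'=-be^\tau,
\end{equation}
where $a,b$ are positive $C^1$ functions with $a+b=1$, both equal to $\frac12$
for sufficiently negative $\tau$. Any pair of functions $r_1,r_2$ on $\RR$
satisfying \eqref{eq:profile} with such $a,b$ will be called a \emph{profile}.
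To a profile we attach the strictly increasing functions
\[
A(\tau)=\exp\int_0^\tau a,\qquad B(\tau)=\exp\int_0^\tau b,
\qquad\text{so that}\quad AB=e^\tau .
\]

A \emph{solution} for a profile is a symmetric tensor $R$ on $S_+$, of class
$W^{2,q}_{\rm loc}$ for all $q<\infty$, with two properties: its eigenvalues are
$r_1(\tau),r_2(\tau)$ for some function $\tau$ on $S_+$, and it satisfies the
Codazzi identity, meaning that $\nabla R$ is totally symmetric.

Regard $R$ as an endomorphism of $T_\nu S^2\subset\RR^3$, and so as an
$\RR^3$-valued one-form. Its symmetry and the Codazzi identity say that this form
is closed. Hence $R=dX$ for a map $X:S_+\to\RR^3$. If the profile comes from a
normalized $f$, then $X$ is an immersion with normal $\nu$ at $X(\nu)$. Its
principal curvatures are $1/r_1$ and $1/r_2$, and they satisfy \eqref{eq:rel}.

Choose locally an orthonormal frame $e_1$, $e_2=\nu\times e_1$ with
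$Re_i=r_ie_i$, and let $\omega_k=g(\nabla_ke_1,e_2)$. Then
$\nabla_kR_{ii}=\nabla_kr_i$ and $\nabla_kR_{12}=e^\tau\omega_k$. The Codazzi
identities $\nabla_1R_{12}=\nabla_2R_{11}$ and $\nabla_2R_{12}=\nabla_1R_{22}$ are
therefore equivalent to
\begin{equation}\label{eq:codazzi}
\omega_1=a\nabla_2\tau,\qquad\omega_2=-b\nabla_1\tau .
\end{equation}
In particular the two components of $\nabla\tau$ determine all of $\nabla R$.
We will use the elliptic operator
\[
\LL w=b\,\nabla^2w(e_1,e_1)+a\,\nabla^2w(e_2,e_2).
\]

\section{Estimate on the radii of curvature}\label{sec:est}

This section bounds the function $\tau$ of a solution from both sides in terms of
its values on the equator.

The upper bound is a form of Hilbert's classical lemma (compare \cite{Ch}). The
structure equation of the unit sphere is
$e_2(\omega_1)-e_1(\omega_2)-\omega_1^2-\omega_2^2=1$. By \eqref{eq:codazzi} it
gives $\LL\tau=1+O(|\nabla\tau|^2)$ locally. So $\LL\tau>0$ almost everywhere
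near a critical point, and (B) implies that
\begin{equation}\label{eq:hilbert}
\tau\text{ has no local maximum in }S_+ .
\end{equation}

The lower bound is the main estimate. For a unit vector $\alpha\in\RR^3$, let
$\xi=\alpha\times\nu$ be the field generating rotations about $\alpha$, and write
$\xi=\xi_1e_1+\xi_2e_2$. On the set where $\xi\neq0$ we apply the maximum
principle to
\begin{equation}\label{eq:G}
G=\frac12\log\left(c_1^2+c_2^2\right),\qquad
c_1=A(\tau)\xi_1,\quad c_2=B(\tau)\xi_2 .
\end{equation}
The $c_i$ are locally defined scalar functions, and $G$ does not depend on the
choice of frame.

With $\lambda=\alpha\cdot\nu$ we have $\nabla_1\xi=\lambda e_2$ and
$\nabla_2\xi=-\lambda e_1$. Hence
\[
e_1(\xi_1)=\omega_1\xi_2,\quad e_2(\xi_1)=\omega_2\xi_2-\lambda,\quad
e_1(\xi_2)=\lambda-\omega_1\xi_1,\quad e_2(\xi_2)=-\omega_2\xi_1 .
\]
Substituting \eqref{eq:codazzi}, and using $A'=aA$ and $B'=bB$, we find that only
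two combinations occur in the four derivatives of $c_1,c_2$:
\begin{equation}\label{eq:dc}
\nabla_1c_1=aAU,\qquad\nabla_2c_1=AV,\qquad
\nabla_1c_2=-BV,\qquad\nabla_2c_2=bBU,
\end{equation}
where
\begin{equation}\label{eq:UV}
U=\xi_1\nabla_1\tau+\xi_2\nabla_2\tau,\qquad
V=a\xi_1\nabla_2\tau-b\xi_2\nabla_1\tau-\lambda .
\end{equation}
It follows that
\[
e^{2G}\nabla_1G=aAc_1U-Bc_2V,\qquad e^{2G}\nabla_2G=bBc_2U+Ac_1V .
\]
This linear system for $U,V$ has determinant $aA^2c_1^2+bB^2c_2^2>0$. Likewise
\eqref{eq:UV} is a linear system for $\nabla\tau$ with determinant
$a\xi_1^2+b\xi_2^2>0$. Therefore
\begin{equation}\label{eq:solve}
|U|+|V|\leq C|\nabla G|,\qquad|\nabla\tau|\leq C(1+|\nabla G|).
\end{equation}
Here and in the rest of this computation, $C$ depends only on an upper bound, at
the point considered, for
\begin{equation}\label{eq:data}
|a'|+\frac1a+\frac1b+\frac AB+\frac BA+\frac1{|\xi|}.
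\end{equation}

Write $E$ for any term bounded by $C(|U|+|V|)|\nabla\tau|$. Apply the identity
$[e_1,e_2]=-\omega_1e_1-\omega_2e_2$ to $c_1$ and to $c_2$. By \eqref{eq:codazzi}
and \eqref{eq:dc}, this gives almost everywhere
\[
\nabla_1V=a\nabla_2U+E,\qquad\nabla_2V=-b\nabla_1U+E .
\]
Consequently
\[
\LL c_1=A\left(ab\nabla_1U+a\nabla_2V+E\right)=AE,\qquad
\LL c_2=B\left(ab\nabla_2U-b\nabla_1V+E\right)=BE .
\]
The second derivative of the relation enters only through $a'$ and $b'=-a'$.
These are always multiplied by $U$, which vanishes at critical points of $G$.
This is the counterpart of the cancellation in \cite{An}.

Since $e^G\geq|\xi|\min\{A,B\}$, the chain rule gives
$|\LL G|\leq C(|U|+|V|)(|\nabla\tau|+|U|+|V|)$. By \eqref{eq:solve},
\begin{equation}\label{eq:LG}
|\LL G|\leq C\left(|\nabla G|+|\nabla G|^2\right).
\end{equation}
The quantities \eqref{eq:data} and $|\nabla G|$ are locally bounded where
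$\xi\neq0$. So (B) gives the following statement, in which no constants appear:

\begin{proposition}\label{prop:min}
Let $R$ be a solution for any profile, continuous on $\overline{S_+}$. Let
$\Omega\subset S_+$ be a connected open set with $\xi\neq0$ on $\overline\Omega$.
Then $\min_{\overline\Omega}G=\min_{\partial\Omega}G$.
\end{proposition}

This cannot be applied to the whole hemisphere, because every rotation has a
fixed point in $\overline{S_+}$. Instead we use a slightly tilted axis on each
half of the hemisphere, and absorb the discrepancy between the two in a band
around the middle. Ellipticity constants will be needed only in that band, and
only for $\tau$ below a fixed level.

Fix a profile for which both $A$ and $B$ are unbounded, and a number $t\in\RR$.
We will find $T$ such that $\tau\geq T$ on the equator implies $\tau\geq t$
everywhere. Set $\ell=2+\log\max\{A(t),B(t)\}$, and choose $t_1\geq\max\{t,0\}$
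with $\min\{A(t_1),B(t_1)\}\geq2e^\ell$. Write $\nu=(n_1,n_2,n_3)$, and define
\[
\Omega^\pm=\overline{S_+}\cap\{\pm n_1\geq0\},\qquad
\Gamma=\overline{S_+}\cap\{n_1=0\},\qquad
\Omega^0=\overline{S_+}\cap\{|n_1|\leq\tfrac12\}.
\]
For $0<\varepsilon\leq\frac14$, let $\xi^0,\xi^\pm$ and $G^0,G^\pm$ correspond to
the axes
\[
\alpha^0=(1,0,0),\qquad\alpha^\pm=(\cos\varepsilon,0,\mp\sin\varepsilon).
\]
Then $\xi^\pm\neq0$ on $\Omega^\pm$, and $|\xi^\pm|\geq\sin\varepsilon$ on the
equator. On $\Omega^0$ all three fields have length at least $\frac12$, and
$|\xi^\pm-\xi^0|\leq\varepsilon$.

At points of $\Omega^0$ where $\tau\geq t_1$, all three functions $G^0,G^\pm$ are
at least $\ell$. At points of $\Omega^0$ where $\tau\leq t_1$, the quantity
\eqref{eq:data} is uniformly bounded, because $a=b=\frac12$ for very negative
$\tau$. So there is a constant $C_1$, depending only on the profile on
$(-\infty,t_1]$, such that at the latter points $G^0$ satisfies \eqref{eq:LG}
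with $C=C_1$, and $|G^\pm-G^0|\leq C_1\varepsilon$. In both cases
\begin{equation}\label{eq:close}
\left|\min\{G^\pm,\ell\}-\min\{G^0,\ell\}\right|\leq C_1\varepsilon
\qquad\text{on }\Omega^0 .
\end{equation}

On $\Omega^0$ let $\vartheta\in[0,\pi]$ be the argument of $n_2+in_3$, and let
$\psi=\exp\left(K(\vartheta-16n_1^2)\right)$. The gradient of
$\vartheta-16n_1^2$ has length at least one. So we can fix $K\geq1$, again
depending only on the profile on $(-\infty,t_1]$, such that
\begin{equation}\label{eq:psi}
\LL\psi>2C_1|\nabla\psi|\qquad\text{on }\Omega^0\cap\{\tau\leq t_1\}.
\end{equation}
Note that $\psi\geq1$ on $\Gamma$, while $\psi\leq e^{\pi-4}<\frac12$ where
$|n_1|=\frac12$. The remaining constants are chosen in this order:
\begin{itemize}
\item $\eta>0$ such that $\eta\psi\leq1$ and $\eta|\nabla\psi|\leq1$ on $\Omega^0$;
\item $\varepsilon\in(0,\frac14]$ such that $4C_1\varepsilon<\eta$;
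\item $T\geq t_1$ such that $\min\{A(T),B(T)\}\sin\varepsilon\geq e^\ell$.
\end{itemize}

Now let $R$ be a solution, continuous on $\overline{S_+}$, with $\tau\geq T$ on
the equator. Then $G^\pm\geq\ell$ on the equator, and $G^0\geq\ell$ on the part of
the equator in $\Omega^0$. Let $m_0=\min_\Gamma\min\{G^0,\ell\}$. By
\eqref{eq:close} and Proposition \ref{prop:min},
\begin{equation}\label{eq:halves}
G^\pm\geq m_0-C_1\varepsilon\qquad\text{on }\Omega^\pm .
\end{equation}
Using \eqref{eq:close} once more gives $G^0\geq m_0-2C_1\varepsilon$ on $\Omega^0$.

Suppose that $m_0<\ell-1$, and consider $\Phi=G^0-\eta\psi$ on $\Omega^0$. Its
minimum on $\Gamma$ is at most $m_0-\eta$. Where $|n_1|=\frac12$ we have
$\Phi\geq m_0-2C_1\varepsilon-\eta/2>m_0-\eta$, and on the equator
$\Phi\geq\ell-1>m_0$. So $\Phi$ attains its minimum at an interior point. At this
point $G^0\leq m_0+1<\ell$, and hence $\tau<t_1$ nearby. Thus almost everywhere
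nearby
\[
\LL\Phi\leq C_1\left(|\nabla G^0|+|\nabla G^0|^2\right)-\eta\LL\psi .
\]
The right side is continuous. At the minimum point
$\nabla G^0=\eta\nabla\psi$, so it is negative there by \eqref{eq:psi}. This
contradicts (B).

Therefore $m_0\geq\ell-1$. Since $C_1\varepsilon<\eta\leq1$, inequality
\eqref{eq:halves} gives
\[
\log\max\{A(\tau),B(\tau)\}\geq G^\pm\geq\ell-2=\log\max\{A(t),B(t)\}
\qquad\text{on }\Omega^\pm,
\]
so that $\tau\geq t$ everywhere. For values of $\tau$ above $T$ we used only
Proposition \ref{prop:min} and the monotonicity of $A$ and $B$, and these hold
for every profile. The result is as follows:

\begin{proposition}\label{prop:lower}
Fix a profile with $A$ and $B$ unbounded. For each $t\in\RR$ there is
$T(t)\geq t$ with the following property. Let $R$ be a solution, continuous on
$\overline{S_+}$, for any profile which agrees with the fixed one on
$(-\infty,T(t)]$. If $\tau\geq T(t)$ on the equator, then $\tau\geq t$ on $S_+$.
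\end{proposition}

\section{Comparison surfaces and flatness}\label{sec:flat}

We now construct the comparison surfaces and deduce Theorem \ref{thm:main}. By
\emph{data} we mean a point $\nu_0\in S_+$, a number $t_0$, and a line in
$T_{\nu_0}S^2$. A solution \emph{takes} these data if $\tau(\nu_0)=t_0$ and
$e_1(\nu_0)$ spans the line.

Consider first a profile with $k=\sup|a-b|<1$. Here the classical method for
Beltrami systems applies \cite{BN,Ve}. Use a stereographic coordinate $z$ in
which $S_+$ is the unit disc $\mathbb D$ and $g=\gamma^2|dz|^2$, where
$\gamma=2/(1+|z|^2)$. We look for $R$ in the form
\[
R=\bar r(\tau)g+\tfrac12\re\left(e^\phi dz^2\right),\qquad
\tau=\re\phi-2\log\gamma,\qquad\bar r=\tfrac12(r_1+r_2),
\]
with $\phi$ a complex function. Such a tensor has the required eigenvalues. It
takes the data if $\phi$ has a suitable value $\phi_0$ at the point $z_0$
corresponding to $\nu_0$. The Codazzi identity is
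$\frac12(e^\phi)_{\bar z}=\gamma^2\,\partial_z\bar r(\tau)$, which becomes
\begin{equation}\label{eq:beltrami}
\phi_{\bar z}=\mu[\phi]\left(\frac{\phi_z+\overline{\phi_{\bar z}}}2
+\frac{2\bar z}{1+|z|^2}\right),\qquad
\mu[\phi]=\bigl(a(\tau)-b(\tau)\bigr)e^{-i\im\phi}.
\end{equation}

For $2\leq q<\infty$ the operator
\[
\mathcal P\sigma(z)=-\frac1\pi\int_{\mathbb D}
\left(\frac{\sigma(\zeta)}{\zeta-z}
+\frac{z\,\overline{\sigma(\zeta)}}{1-\bar\zeta z}\right)d^2\zeta
\]
is bounded from $L^q(\mathbb D)$ to $W^{1,q}(\mathbb D)$. It satisfies
$(\mathcal P\sigma)_{\bar z}=\sigma$, and $\re\mathcal P\sigma=0$ on
$\partial\mathbb D$. The operator $\mathcal S\sigma=(\mathcal P\sigma)_z$ is an
isometry of $L^2$, since by this boundary condition the Jacobian of
$\mathcal P\sigma$ has integral zero. By interpolation we can fix $q>2$ with
$k(\|\mathcal S\|_{L^q\to L^q}+1)<2$.

Given $\chi\in C(\overline{\mathbb D})$, we have $|\mu[\chi]|\leq k$. So the
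contraction principle gives a unique $\sigma\in L^q$ with
\[
\sigma=\mu[\chi]\left(\frac{\mathcal S\sigma+\bar\sigma}2
+\frac{2\bar z}{1+|z|^2}\right).
\]
It depends continuously on $\chi$, and $\|\sigma\|_{L^q}\leq C(k)$. Hence
$\chi\mapsto\phi_0+\mathcal P\sigma-\mathcal P\sigma(z_0)$ is a continuous map of
$C(\overline{\mathbb D})$ to itself with precompact image. Schauder's theorem
gives a fixed point $\phi\in W^{1,q}$, which solves \eqref{eq:beltrami} with
$\phi(z_0)=\phi_0$.

The corresponding one-form $R$ is continuous and weakly closed, so $R=dX$ with
$X\in C^1$. The gradient of $h=X\cdot\nu$ is the tangential part of $X$. Thus
$h\in C^2$ and $R=\nabla^2h+hg$. The eigenvalues of this tensor are distinct and
satisfy $\frac12(r_1+r_2)-\bar r(\log(r_1-r_2))=0$. This is a $C^2$ equation for
$h$, and it is elliptic because its derivatives with respect to $r_1$ and $r_2$
are $b$ and $a$. By (A), $R$ has the regularity required of a solution. To
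summarize:

\begin{proposition}\label{prop:exist}
If $k=\sup|a-b|<1$, then any data are taken by a solution which is continuous on
$\overline{S_+}$ and has $\tau$ constant on the equator. This solution satisfies
$|\tau-t_0|\leq C(k)$.
\end{proposition}

Return now to the given function $f$. Fix $\kappa^\flat\in(0,\kappa_\infty)$, and
call a normalized function an \emph{extension} if it agrees with $f$ on
$[0,\kappa^\flat]$. The profiles of all extensions agree for $\tau\geq t^\flat$,
where $t^\flat$ corresponds to $\kappa^\flat$. In particular, whether $A$ or $B$
is bounded does not depend on the extension. There are two cases.

\smallskip
\emph{Case 1: $A$ and $B$ are both unbounded.} Fix one extension, and let
$T(\cdot)$ be given by Proposition \ref{prop:lower} for its profile. Consider data
with $t_0\geq T(t^\flat)$, and put $T'=T(t_0+1)$, so that $T'>T(t^\flat)$. Alter
the profile on $(T',\infty)$ so that $a=\frac12$ for large $\tau$. Then $k<1$, and
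Proposition \ref{prop:exist} gives a solution for the altered profile which takes
the data. Let $t_b$ be the value of $\tau$ on the equator.

By \eqref{eq:hilbert} we have $\tau\leq t_b$. Thus $t_b\geq t_0\geq T(t^\flat)$,
and Proposition \ref{prop:lower} gives $\tau\geq t^\flat$. If $t_b\geq T'$, the
same proposition would give $\tau(\nu_0)\geq t_0+1$, which is false. Hence
\[
t^\flat\leq\tau\leq T'\qquad\text{on }S_+ .
\]
In this range the altered profile agrees with that of every extension, so $R$ is
a solution for all of them. Moreover $|r_i|<e^{T'}$, and so
$|X-X(\nu_0)|\leq\pi e^{T'}$.

\smallskip
\emph{Case 2: one of $A$, $B$ is bounded.} In this case half of a surface of
revolution will do (compare \cite{ST}). Suppose that $A$ is bounded; if $B$ is
bounded, exchange the roles of the two principal directions. Take any extension,
and any data with $t_0\geq t^\flat$. Then $B=e^\tau/A$ is a diffeomorphism from
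$\RR$ to $(0,\infty)$.

Choose a horizontal unit vector $\alpha$ orthogonal to the prescribed direction
of $e_2(\nu_0)$. The field $\xi=\alpha\times\nu$ has no zero in $S_+$, and it
points along that direction at $\nu_0$. Define $R$ by
\[
e_2=\xi/|\xi|,\qquad B(\tau)|\xi|=B(t_0)|\xi(\nu_0)| .
\]
For this frame $\omega_1=0=a\nabla_2\tau$ and
$\omega_2=\nabla_1\log|\xi|=-b\nabla_1\tau$. So \eqref{eq:codazzi} holds, and $R$
is a solution taking the data.

Put $s=\alpha\cdot\nu$, so that $|\xi|=\sqrt{1-s^2}$ and $\tau$ is a function of
$s$. A primitive of $R$ is
\[
X=r_2\,(\nu-s\alpha)+\left(\int r_1\,ds\right)\alpha .
\]
Now
\[
|r_i||\xi|\leq A(\tau)B(\tau)|\xi|\leq B(t_0)\sup A
=e^{t_0}\exp\int_{t_0}^\infty a=:M,
\]
and $M$ does not depend on the extension. It follows that
$|X-X(\nu_0)|\leq(2+\pi)M$.

\smallskip
The two cases together give the comparison surfaces:

\begin{proposition}\label{prop:barrier}
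There are $\kappa_*\in(0,\kappa^\flat]$ and a function
$L:(0,\kappa_*]\to(0,\infty)$ with the following property. For every extension of
$f$, any data with $r_1(t_0)=1/\kappa$ and $0<\kappa\leq\kappa_*$ are taken by a
solution $R=dX$ such that $|X-X(\nu_0)|\leq L(\kappa)$ on $S_+$.
\end{proposition}

Now let $0<\kappa\leq\kappa_*$, and let $u$ solve \eqref{eq:rel} on a
neighbourhood of the closed disc $\overline D=\overline{D_{L(\kappa)}(x_0)}$. We
claim that $\kappa_1(x_0)\neq\kappa$.

Suppose that $\kappa_1(x_0)=\kappa$. Choose an extension which agrees with $f$ on
the range of $\kappa_1$ over a compact neighbourhood of $\overline D$. Then $u$
solves the extended relation there. Apply Proposition \ref{prop:barrier} with
$\nu_0=\nu(Du(x_0))$ and with the first principal direction of the graph at $x_0$
as the prescribed line. Then $R(\nu_0)$ is the inverse of the shape operator of
the graph at $x_0$.

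Translate $X$ so that $X(\nu_0)$ lies over $x_0$. For $p\in\RR^2$, let $y(p)$ be
the horizontal part of $X(\nu(p))$. Then $y$ maps $\RR^2$ into $\overline D$. It is
a $C^1$ local diffeomorphism, since $X$ is an immersion with no vertical tangent
plane. Near each point, $X$ therefore parametrizes the graph of a function $v$
with $Dv(y(p))=p$. This function is $C^2$, solves the extended relation, and has
$\det D^2v<0$. In particular its graph has no umbilic points, and
$Dy=(D^2v)^{-1}$ reverses orientation.

Consider the vector field
\[
Z(p)=p-Du(y(p))=(Dv-Du)(y(p)),\qquad p\in\RR^2 .
\]
Since $Du$ is bounded on $\overline D$, the zeros of $Z$ form a compact set, and
$Z$ has degree one on large circles. By Proposition \ref{prop:contact} the set of
non-isolated zeros is open. It is also closed and bounded, so it is empty. Thus
$Z$ has finitely many zeros, and their indices add up to one.

On the other hand, $y$ reverses orientation, so by Proposition \ref{prop:contact}
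every zero of $Z$ has positive index. At the zero $p=Du(x_0)$ the Hessians of $u$
and $v$ agree, so the index there is at least two. This contradiction proves the
claim.

Finally let $u$ be a solution on $D_{2\rho}(0)$, where
$\rho>\max\{L(\kappa),1/\kappa\}$. By the claim, $\kappa_1$ omits the value
$\kappa$ on the connected set $D_\rho(0)$. By \eqref{eq:sphere} it takes some
smaller value there. We conclude:

\begin{proposition}\label{prop:local}
If $0<\kappa\leq\kappa_*$ and $\rho>\max\{L(\kappa),1/\kappa\}$, then every $C^2$
solution of \eqref{eq:rel} on $D_{2\rho}(0)$ satisfies $\kappa_1<\kappa$ on
$D_\rho(0)$.
\end{proposition}

For an entire solution, let $\rho\to\infty$ and then $\kappa\to0$. This gives
$\kappa_1=0$, and hence $\kappa_2=f(0)=0$, at every point. So $u$ is affine, and
Theorem \ref{thm:main} is proved.

\section{Remarks on the rate of decay}\label{sec:rate}

Proposition \ref{prop:local} says that the curvature at the centre of a disc
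tends to zero as the radius grows, uniformly over all solutions. It gives no
rate. The rate in Heinz's estimate for minimal graphs is recovered if
\begin{equation}\label{eq:nondeg}
-\Lambda\leq f'\leq-\Lambda^{-1}\qquad\text{on }(0,\kappa^\flat]
\end{equation}
for some $\Lambda\geq1$. This holds for every relation \eqref{eq:W} satisfied by
planes, on the component through the origin. It also allows the relation to have
a corner at the umbilic.

Under \eqref{eq:nondeg}, the ratio $b/a=\kappa^2|f'|/f^2$ lies between
$\Lambda^{-3}$ and $\Lambda^3$ for $\tau\geq t^\flat$. So the profile of a fixed
extension already has $k<1$, and Proposition \ref{prop:exist} gives solutions
with $|\tau-t_0|\leq C(k)$. If $t_0\geq t^\flat+C(k)$, these are solutions for
every extension. Since $e^{t_0}\leq(1+\Lambda)/\kappa$, Proposition
\ref{prop:barrier} holds with $L(\kappa)=C_2/\kappa$ for some $C_2\geq1$ and some
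$\kappa_*>0$. Now take $\kappa=2C_2/\rho$ in Proposition \ref{prop:local}, and use
$|\kappa_2|\leq\Lambda\kappa_1$. This yields:

\begin{theorem}\label{thm:rate}
Let $f$ be as in Theorem \ref{thm:main} with $\kappa_0=0$, and suppose
\eqref{eq:nondeg} holds for some $\kappa^\flat>0$. There are constants $C$ and
$\rho_0$, depending only on the restriction of $f$ to $[0,\kappa^\flat]$, such
that every $C^2$ solution of \eqref{eq:rel} on $D_{2\rho}(0)$ with
$\rho\geq\rho_0$ satisfies
\[
|\kappa_1|+|\kappa_2|\leq\frac C\rho\qquad\text{on }D_\rho(0).
\]
\end{theorem}

The behaviour of the relation at large curvature plays no part in this estimate.
The order $1/\rho$ is optimal, as dilations of any non-planar minimal graph show.

The hypothesis $f'<0$ in Theorem \ref{thm:main} cannot be weakened to $f'\leq0$.
If $f$ vanishes on an interval $[0,\delta]$, then $u=-\delta x_1^2/2$ is an entire
solution, with $0<\kappa_1\leq\delta$ and $\kappa_2=0$.

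The index count uses the fact that the surface is a graph over a whole disc. It
therefore does not decide whether the results of \cite{FGM} on complete
multigraphs extend to all elliptic relations.

\begin{thebibliography}{FGM}

\bibitem[An]{An} B. Andrews, \emph{Moving surfaces by non-concave curvature
functions}, Calc. Var. Partial Differential Equations \textbf{39} (2010),
649--657.

\bibitem[Be]{Be} S. Bernstein, \emph{\"Uber ein geometrisches Theorem und seine
Anwendung auf die partiellen Differentialgleichungen vom elliptischen Typus},
Math. Z. \textbf{26} (1927), 551--558.

\bibitem[BN]{BN} L. Bers and L. Nirenberg, \emph{On linear and non-linear elliptic
boundary value problems in the plane}, Convegno Internazionale sulle Equazioni
Lineari alle Derivate Parziali (Trieste, 1954), Cremonese, Rome, 1955, 141--167.

\bibitem[Ch]{Ch} S.-S. Chern, \emph{Some new characterizations of the Euclidean
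sphere}, Duke Math. J. \textbf{12} (1945), 279--290.

\bibitem[FGM]{FGM} I. Fern\'andez, J. A. G\'alvez and P. Mira, \emph{Quasiconformal
Gauss maps and the Bernstein problem for Weingarten multigraphs}, Amer. J. Math.
\textbf{145} (2023), 1887--1921.

\bibitem[FO]{FO} R. Finn and R. Osserman, \emph{On the Gauss curvature of
non-parametric minimal surfaces}, J. Analyse Math. \textbf{12} (1964), 351--364.

\bibitem[GM]{GM} J. A. G\'alvez and P. Mira, \emph{Uniqueness of immersed spheres
in three-manifolds}, J. Differential Geom. \textbf{116} (2020), 459--480.

\bibitem[GT]{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial
differential equations of second order}, 2nd ed., Springer, Berlin, 1983.

\bibitem[HW]{HW} P. Hartman and A. Wintner, \emph{On the local behavior of
solutions of non-parabolic partial differential equations}, Amer. J. Math.
\textbf{75} (1953), 449--476.

\bibitem[He]{He} E. Heinz, \emph{\"Uber die L\"osungen der
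Minimalfl\"achengleichung}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. (1952),
51--56.

\bibitem[Ho]{Ho} H. Hopf, \emph{\"Uber Fl\"achen mit einer Relation zwischen den
Hauptkr\"ummungen}, Math. Nachr. \textbf{4} (1951), 232--249.

\bibitem[Je]{Je} H. Jenkins, \emph{On two-dimensional variational problems in
parametric form}, Arch. Rational Mech. Anal. \textbf{8} (1961), 181--206.

\bibitem[RS]{RS} H. Rosenberg and R. Sa Earp, \emph{The geometry of properly
embedded special surfaces in $\RR^3$; e.g., surfaces satisfying $aH+bK=1$, where
$a$ and $b$ are positive}, Duke Math. J. \textbf{73} (1994), 291--306.

\bibitem[ST]{ST} R. Sa Earp and E. Toubiana, \emph{Sur les surfaces de Weingarten
sp\'eciales de type minimal}, Bol. Soc. Brasil. Mat. \textbf{26} (1995), 129--148.

\bibitem[Si]{Si} L. Simon, \emph{A H\"older estimate for quasiconformal maps
between surfaces in Euclidean space}, Acta Math. \textbf{139} (1977), 19--51.

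\bibitem[Ve]{Ve} I. N. Vekua, \emph{Generalized analytic functions}, Pergamon
Press, Oxford, 1962.

\end{thebibliography}

\end{document}
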